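\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,slashed,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\sn}{\slashed{\nabla}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\Db}{\underline{D}}
\newcommand{\Hb}{\underline{H}}
\newcommand{\ab}{\underline{a}}
\newcommand{\fb}{\underline{f}}
\newcommand{\pb}{\underline{p}}
\newcommand{\yb}{\underline{y}}
\newcommand{\kb}{\underline{\kappa}}
\newcommand{\zb}{\underline{\zeta}}
\newcommand{\chib}{\underline{\chi}}
\newcommand{\etab}{\underline{\eta}}
\newcommand{\omb}{\underline{\omega}}
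\newcommand{\psib}{\underline{\psi}}
\newcommand{\Psib}{\underline{\Psi}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\afb}{\underline{\mathfrak{a}}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\CH}{\mathcal{CH}}
\newcommand{\nv}{\mathbf{n}}
\newcommand{\vv}{\langle v\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\step}[1]{\medskip\noindent\underline{\textit{#1}}}

\begin{document}

\title[Stable transition from null to spacelike singularities]{Stable Transition from Null to Spacelike Singularities without Symmetry in Spacetime Dimensions $n\geq4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the maximal future development of a class of trapped characteristic data for the Einstein-scalar field equations in spacetime dimensions $n\geq4$. No symmetry is assumed, and the initial cross sections may have any shape. The scalar curvature blows up along every future inextendible causal curve. For an open set of data with inverse polynomial tails, the future boundary contains a weakly singular Cauchy horizon across which the metric extends continuously, and every generator of this horizon ends at the edge of a spacelike singularity. The spacelike singularity is asymptotically pointwise Kasner, and its exponents tend to $(1,0,\dots,0)$ at the junction. Transitions of this kind were previously known only under symmetry assumptions.
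\end{abstract}

\maketitle

\section{Introduction}
The theorems of Penrose and Hawking show that solutions of Einstein's equations are often geodesically incomplete. They do not describe the boundary at which the geodesics end, and such a description is what Strong Cosmic Censorship requires. Two kinds of singular boundary are known to be stable without symmetry.

The first is the quiescent spacelike singularity, predicted in the presence of a scalar field by Belinskii and Khalatnikov \cite{BK}. Its stability was proved by Rodnianski and Speck \cite{RS1,RS2} and, for all sub-critical Kasner solutions, by Fournodavlos, Rodnianski and Speck \cite{FRS}. Oude Groeniger, Petersen and Ringstr\"om \cite{OPR} removed the need for a background solution. These results were localized in space by Beyer and Oliynyk \cite{BO}, by Beyer, Oliynyk and Zheng \cite{BOZ}, by Zheng \cite{Zheng} in all dimensions $n\geq4$, and by Franco-Grisales \cite{FG}. Localization makes the theory applicable when only a part of the boundary is spacelike, as is expected inside a black hole.

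The second is the weak null singularity, into which the Cauchy horizon of a charged or rotating black hole is turned by mass inflation \cite{PI,Daf1}. The metric extends continuously across it although the curvature is unbounded. Luk \cite{Luk} constructed such singularities without symmetry. Their formation inside rotating vacuum black holes is the subject of the theorems of Dafermos and Luk \cite{DL} and of Luk and Sbierski \cite{LS}.

It is conjectured that a generic black hole formed in collapse contains both kinds: the null singularity breaks down and a spacelike one takes over. See \cite{Daf2} and the introductions of \cite{VdM2,VdM3}. In spherical symmetry, with a charged scalar field, Van de Moortel proved the breakdown \cite{VdM1}, described the transition \cite{VdM2} and constructed asymptotically flat examples \cite{VdM3}. He conjectured that the same transition occurs for the Einstein-scalar field equations without symmetry. Neither of the two theories above reaches it. The theorems on null singularities need a positive lower bound on the area element, while those on spacelike singularities need the Kasner exponents to remain in a compact subset of the sub-critical range. Both conditions fail at the junction.

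In this article we prove that the transition occurs, and is stable, without symmetry. We treat the two singularities and their junction with a single time function and a single energy estimate.

\subsection{The Einstein-scalar field equations}
On a Lorentzian manifold of dimension $n\geq4$ we study
\begin{equation}\label{ESF}
\Ric(g)=d\varphi\otimes d\varphi,\qquad \Box_g\varphi=0 .
\end{equation}
The normalization of \cite{Zheng} is obtained by replacing $\varphi$ with $\sqrt2\varphi$. Singularities will lie to the future, and we put $N=n-2$.

\subsection{Kasner-scalar field spacetimes}
The fields $g=-dt^2+\sum_{i=0}^N|t|^{2q_i}(dx^i)^2$ and $\varphi=-q_\varphi\log|t|$, $t<0$, solve \eqref{ESF} when
\begin{equation}\label{Kasner}
\sum_{i=0}^Nq_i=1,\qquad \sum_{i=0}^Nq_i^2+q_\varphi^2=1 .
\end{equation}
The exponents are sub-critical if $q_i+q_j-q_l<1$ whenever $i\neq j$. The point $(1,0,\dots,0)$ lies on the boundary of this range. The corresponding metric is flat, and $t=0$ is then a Cauchy horizon.

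\subsection{Related works}
The closest result is that of Van de Moortel \cite{VdM2}. Like ours, it starts from characteristic data inside the trapped region with a tail of size $v^{-s}$, $s>1$. It shows in spherical symmetry that the exponents approach $(1,0,0)$ at the rate $1/v$. We find the same rate for the leading exponent. Dafermos \cite{Daf3} showed that a Cauchy horizon need not break down, and this alternative also appears in our theorem. Weak null singularities without symmetry have been constructed for fluids \cite{Song} and for Vlasov matter \cite{SSW}.

The idea that the geometry near an inner horizon resembles a family of colliding plane waves comes from the physics literature; see \cite{Ori}. Hamilton \cite{Ham} argued that slow accretion makes mass inflation end in a spacelike singularity. For colliding plane waves, formula \eqref{area-intro} below is exact and classical \cite{Sze}.

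Several of our tools also have precedents. Interpolation between sharp low order bounds and a crude high order bound is the strategy of \cite{RS2,FRS}. Different formulations of the equations at low and high order, and localization by extension to a torus, are used in \cite{BOZ,Zheng}. Our comparison principle is a form of the light cone estimates for Gowdy spacetimes \cite{Mon,Rin}. The convergence of the Kasner exponents is an analogue of Ringstr\"om's theorem on the asymptotic velocity \cite{Rin}.

\subsection{A rough version of the main theorem}
Data are given on two null hypersurfaces $H=\{u=0\}$ and $\Hb=\{v=0\}$ that meet in a closed manifold $S$. Here $u,v\in[0,\infty)$ are coordinates of Eddington--Finkelstein type. We assume that the sections are trapped and that their mean curvature vector is long, which expresses that mass inflation has begun. We also assume that the scalar field increases slowly along the generators, and that the shear is at most a fixed multiple of its derivative. This multiple is arbitrary. The precise conditions are in Definition~\ref{adm}. Let $\rho$ be the area element of the sections, normalized to be $1$ on $H\cap\Hb$.

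\begin{thm}[Rough version of Theorem~\ref{main}]
The maximal future development of such data is the region $\{\rho>0\}$, where, up to a small error,
\begin{equation}\label{area-intro}
\rho=\rho|_{H}+\rho|_{\Hb}-1 .
\end{equation}
The scalar curvature blows up on the entire future boundary. The set $\Sc=\{\rho=0\}$ is a spacelike singularity, and Kasner exponents exist at each of its points.

If $\pa_v\varphi\approx v^{-s}$ on $H$ for large $v$, with $s>1$, then the boundary contains a Cauchy horizon $\CH\subset\{v=\infty\}$ across which the metric extends continuously. If in addition $H$ and $\Hb$ together lose enough area, then $\CH$ and $\Sc$ meet along a topological copy of $S$. There the exponents tend to $(1,0,\dots,0)$, with $1-q_0\approx1/v$.
\end{thm}

Proposition~\ref{open} shows that all these hypotheses hold on a nonempty open set of free data, for any prescribed metric on $S$.

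\begin{rem}
As in \cite{Luk,VdM2}, the data are posed inside the trapped region. We do not prove that they arise from generic asymptotically flat data. The scalar field is essential to the argument, and we make no claim about vacuum.
\end{rem}

\subsection{Overview of the proof}\leavevmode

\step{The time function.}
Let $-\kappa$ and $-\kb$ be the null expansions and $\Omega$ the null lapse. We use $w=\log(\kappa\kb/\Omega^2)$ as time. The mean curvature vector of the sections has squared length $-e^w$. The function $w$ tends to infinity on both $\CH$ and $\Sc$, so it synchronizes the two singularities. The terms by which the equations differ from those of plane symmetry carry a factor $e^{-w}$.

\step{Lower order estimates.}
After division by the expansions, the null derivatives of the metric and of $\varphi$ obey a maximum principle. It shows that the scalar field remains dominant, and hence that $w$ increases much faster than the metric of the sections varies. As a result, derivatives up to a high order $m$ grow at most like $e^{C\delta w}$, where $\delta$ is small. This step loses derivatives.

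\step{Highest order estimates.}
In a suitably boosted frame, the Bianchi equations are part of a symmetric hyperbolic system with bounded coefficients. This bounds about $2m$ derivatives by $e^{(\Lambda+2)w}$, with $\Lambda$ independent of $m$. For $m$ much larger than $\Lambda$, interpolation recovers the lost derivatives.

\step{The boundary.}
The area element extends regularly through $\Sc$ and locates it. A monotonicity formula on the past of a point of $\Sc$ gives the Kasner exponents. A pair of Volterra equations gives the behavior at $\CH$ and at the junction.

\section{Preliminaries}

\subsection{Coordinates and frames conventions}
Let $S$ be a closed $N$-manifold with a fixed finite atlas, and let $Q=[0,\infty)^2\times S$, with coordinates $(u,v,\theta^i)$. We use the double null gauge
\begin{equation}\label{metric}
g=-4\Omega^2\,du\,dv+\gamma_{ij}(d\theta^i-b^idu)(d\theta^j-b^jdu),\qquad b|_{\Hb}=0 .
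\end{equation}
The future null vector fields $L=\pa_v$ and $\Lb=\pa_u+b^i\pa_i$ satisfy $g(L,\Lb)=-2\Omega^2$. We write $S_0=H\cap\Hb$, and $\sn$ for the projection of the Levi-Civita connection to the sections $\{u,v=\text{const}\}$. The \emph{conjugate} of a statement is obtained by exchanging $u$ with $v$, and underlined with non-underlined quantities.

Until Section~\ref{sec:loc} we take $S=\mathbb T^N$. We choose a $\gamma$-orthonormal frame $e_A=e_A^i\pa_i$, $1\le A\le N$, on $S_0$ by the Gram--Schmidt process. We extend it by $\sn_{\Lb}e_A=0$ along $\Hb$ and then by $\sn_Le_A=0$. Thus $\sn_{\Lb}e_A=\varpi_{BA}e_B$, where $\varpi$ is antisymmetric and vanishes on $\Hb$. The inverse of $(e_A^i)$ is $(e^A_i)$. Tensors on the sections are identified with their frame components. The symbol $\pa^\alpha$ denotes coordinate derivatives in all of $(u,v,\theta)$, and $*$ denotes a sum of contractions with constant coefficients.

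\subsection{Constants and inequalities}
A constant $K\geq1$ is given. We then choose, in this order, a large integer $m$, a larger integer $M$, a small $\delta>0$ and a small $\ep>0$. Constants implicit in $\lesssim$ and $\approx$ depend only on $K$ and $n$, unless we say otherwise. Constants denoted by $C$ may also depend on $m$. Neither kind depends on $\delta$, on $\ep$ or on the bootstrap time.

\subsection{Local existence}\label{sec:local}
Characteristic data consist of smooth $(\gamma,\varphi,\Omega)$ on $H\cup\Hb$ satisfying the Raychaudhuri equations \eqref{Ray}, together with the one-form $\eta$ of \eqref{conn} on $S_0$. We use the following standard facts.
\begin{enumerate}[(L1)]
\item The data determine a smooth solution of the form \eqref{metric} near $S_0$ in $Q$ \cite{Ren,CP}.
\item Solutions are unique in the domain of dependence of their data.
\item A solution that is smooth up to a compact spacelike hypersurface $\Sigma$, with boundary in $H\cup\Hb$, extends to a neighborhood of $\Sigma$ in $Q$.
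\end{enumerate}
For (L3), one first solves the Cauchy problem from $\Sigma$, up to the null boundary of its domain of dependence. Near $\pa\Sigma$ one then applies \cite{Ren} to that null boundary and $H$ or $\Hb$. The two pieces join smoothly, since their transversal derivatives satisfy the same transport equations with the same initial values. The coordinates are extended by the method of characteristics.

\section{Frame formalism of the Einstein-scalar field equations}

\subsection{Connection coefficients}
Let $\chi=\frac12\mathcal L_L\gamma$ and $\omega=-L\log\Omega^2$, with conjugates $\chib$ and $\omb$. The connection is given by
\begin{equation}\label{conn}
\begin{gathered}
\nabla_LL=-\omega L,\qquad \nabla_{\Lb}L=2\Omega^2\eta_Ae_A,\qquad \nabla_{e_A}L=\chi_{AB}e_B+\etab_AL,\\
\nabla_Le_A=\sn_Le_A+\etab_AL,\qquad
\nabla_{e_A}e_B=\sn_{e_A}e_B+\frac{\chi_{AB}\Lb+\chib_{AB}L}{2\Omega^2}
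\end{gathered}
\end{equation}
and the conjugate formulas, where $\eta+\etab=\sn\log\Omega^2$. We set
\[
\kappa=-\tr\chi,\qquad f=L\varphi,\qquad \psi=(f,\chi),\qquad |\psi|^2=f^2+|\chi|^2,
\]
and define $\kb,\fb,\psib$ by conjugation. The basic unknown is
\[
G=(e_A^i,\ e^A_i,\ \varphi,\ \log\Omega^2,\ \eta_A,\ b^i).
\]

\subsection{A complete system}
The letter $\Ec$ stands for $\Omega^2$ times a polynomial, depending only on $n$, in the entries of $G$ other than $b$ and their $\theta$-derivatives of order at most two. The commutators of the frame give
\begin{equation}\label{frame}
\begin{gathered}
Le_A^i=-\chi_{AB}e_B^i,\qquad \Lb e_A^i=e_A(b^i)+(\varpi_{BA}-\chib_{AB})e^i_B,\\
Lb^i=2\Omega^2(\etab-\eta)_Ae_A^i=\Ec .
\end{gathered}
\end{equation}
The null structure equations (see \cite{Chr,RSR} for the vacuum case) take the form
\begin{gather}
L\kappa+\omega\kappa=|\psi|^2,\label{Ray}\\
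\sn_{\Lb}\psi=\tfrac12(\kappa\psib+\kb\psi)+\Ec,\label{psi}\\
\Lb\omega=\psi\cdot\psib-\kappa\kb+\Ec,\label{omega}\\
\sn_L\eta=\kappa\eta-\chi\cdot\eta+\Div_\gamma\chi+\sn\kappa-\kappa\sn\log\Omega^2-f\sn\varphi,\label{eta}
\end{gather}
together with their conjugates and
\begin{equation}\label{varpi}
L\varpi=[\chib,\chi]+\Ec .
\end{equation}
Equations \eqref{Ray}, \eqref{omega} and \eqref{eta} come from $\Ric(L,L)$, $\Ric(L,\Lb)$ and $\Ric(L,e_A)$. Equation \eqref{psi} abbreviates the wave equation and the equation for $\Ric(e_A,e_B)$, which in full are
\begin{align*}
\Lb f&=\tfrac12(\kappa\fb+\kb f)+\Omega^2(\Delta_\gamma\varphi+2\eta\cdot\sn\varphi),\\
\sn_{\Lb}\chi_{AB}&=\tfrac12(\kappa\chib+\kb\chi)_{AB}
+\Omega^2\bigl(2\sn_{(A}\eta_{B)}+2\eta_A\eta_B-\Ric(\gamma)_{AB}+e_A\varphi\,e_B\varphi\bigr).
\end{align*}
Equation \eqref{varpi} follows from the first Bianchi identity. The trace of \eqref{psi} and of its conjugate gives
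\begin{equation}\label{kappa}
\Lb\kappa=\kappa\kb+\Ec,\qquad L\kb=\kappa\kb+\Ec .
\end{equation}

\subsection{Time slicing and rescaled variables}
Where $\kappa,\kb>0$ we define
\[
w=\log\frac{\kappa\kb}{\Omega^2},\qquad D=\frac L\kappa,\qquad \Psi=\frac\psi\kappa,\qquad a=\frac f\kappa,\qquad p=\frac{f^2}{\kappa},
\]
and the conjugates $\Db,\Psib,\ab,\pb$.

\subsection{Initial data}
Put $h=\ep^{-1}e^{u+v}$.

\begin{defn}\label{adm}
Smooth characteristic data are \emph{admissible}, with parameters $(K,M,\delta,\ep)$, if $\Omega^2=\Omega_0(\theta)^2e^{-u-v}$ on $H\cup\Hb$ with $0<\Omega_0\leq\ep$, and the following hold.
\begin{enumerate}
\item[(A1)] On $H$,
\[
0<f\leq\delta,\qquad K^{-1}f^2\leq\kappa\leq Kf^2,\qquad |\chi|+|\sn_L\psi|\leq Kf,
\]
and the conjugate inequalities hold on $\Hb$.
\item[(A2)] The following are bounded in absolute value by $h^\delta$: the functions $1/f$ on $H$ and $1/\fb$ on $\Hb$; the components $\gamma^{ij}$; the tangential derivatives of order $0,\dots,M$ of $\gamma_{ij}$, $\varphi$ and $\log\Omega^2$ on $H$ and on $\Hb$; and those of $\eta_i$ on $S_0$.
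\end{enumerate}
\end{defn}

The form of $\Omega$ says that $e^{-v}$ and $e^{-u}$ are affine parameters on $H$ and $\Hb$. The constraint on $H$ is then $L\kappa+\kappa=|\psi|^2$, so $\kappa\approx f^2$ is the natural size of $\kappa$ when $f$ varies slowly.

\begin{lem}\label{jets}
Admissible data determine all derivatives of $G$ along $H\cup\Hb$. If $M$ is large in terms of $m$, then on $H\cup\Hb$
\[
|\pa^\alpha G|\leq h^{C\delta}\quad(|\alpha|\leq4m),\qquad \kappa,\kb\geq h^{-3\delta},\qquad w\geq\tfrac12\log h .
\]
\end{lem}

\begin{proof}
Call a function moderate if it is bounded by $h^{C\delta}$. A linear ODE along a generator, with coefficients $O(\delta)$ and with moderate source and initial value, has a moderate solution.

On $H$, if $X$ is a coordinate $\theta$-derivative of the vector field $e_A$, then $\sn_LX$ involves only the data and lower derivatives of $e_A$. Estimating $|X|_\gamma$ inductively shows that the tangential derivatives of
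\[
G_0=(e_A^i,e^A_i,\varphi,\log\Omega^2,\psi)
\]
are moderate on $H$. The conjugate statement holds on $\Hb$. By \eqref{eta} and its conjugate, the tangential derivatives of $\eta$ and $\etab$ are moderate on both hypersurfaces.

Let $G_1=(\eta,b,\psib,\varpi,\omb)$. Suppose that on $H$ the tangential derivatives of $\pa_u^jG_0$, $j\leq i$, and of $\pa_u^jG_1$, $j<i$, are moderate. Apply $\pa_u^i$ and $\theta$-derivatives to the $L$-equations for the entries of $G_1$, in the order listed. We obtain ODEs of the type above, whose initial values on $S_0$ are tangential derivatives along $\Hb$. The equations themselves give the $v$-derivatives. Hence the tangential derivatives of $\pa_u^iG_1$ are moderate. The $\Lb$-equations for $G_0$ then express $\pa_u^{i+1}G_0$ through quantities already estimated. Each round costs at most three tangential derivatives. On $\Hb$ we argue in the same way, with $G_0=(e_A^i,e^A_i,\varphi,\log\Omega^2,\psib,b,\varpi)$ and $G_1=(\etab,\psi,\omega)$.

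On $H$ we have $\kappa\geq K^{-1}h^{-2\delta}$ by (A1) and (A2). Also $\int_0^\infty|\Ec|\,dv\leq\ep$ there, so \eqref{kappa} gives $\kb\geq K^{-1}\ep^{2\delta}-\ep$. The conjugate bounds hold on $\Hb$. Finally $\Omega^2\leq h^{-1}$, so $w\geq(1-6\delta)\log h$.
\end{proof}

\section{A priori estimates}\label{sec:est}

\subsection{Bootstrap assumptions}
We call $T\in\mathbb R$ \emph{good} if there is a smooth solution with $\kappa,\kb>0$ on a relatively open subset of $Q$ containing $S_0$, such that the subset $\Dc_T=\{w\leq T\}$ is compact and, on $\Dc_T$,
\begin{equation}\label{boot}
\begin{gathered}
w\geq\tfrac14\log\ep^{-1},\qquad \kappa,\kb\geq e^{-\sqrt\delta w},\\
|\pa^\alpha G|\leq e^{\sqrt\delta w}\quad(|\alpha|\leq m-1),\qquad
|\pa^\alpha G|\leq e^{w/10}\quad(|\alpha|\leq m+2).
\end{gathered}
\end{equation}
In this section $T$ is good and all estimates are on $\Dc_T$. A quantity is \emph{tame} if it is bounded by $e^{C\delta w}$. Since $\ep$ is chosen last, $w$ and all constants depending on $\delta$ are tame.

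By \eqref{frame}, the entries of $Y=(\psi,\psib,\varpi)$ are polynomials in $G$ and $\pa G$. Thus $\Omega^2=\kappa\kb e^{-w}\leq e^{-w+C\sqrt\delta w}$. For $|\alpha|\leq m$, each monomial of $\Omega^{-2}\pa^\alpha\Ec$ contains at most one derivative of $G$ of order $m$ or more. Therefore
\begin{equation}\label{err}
|\pa^\alpha\Ec|\leq e^{-4w/5},\qquad|\alpha|\leq m .
\end{equation}
Equations \eqref{Ray}, \eqref{psi} and \eqref{kappa} now give
\begin{align}
Dw&=1+|\Psi|^2+O(e^{-3w/4}),\label{Dw}\\
\sn_{\Db}\Psi&=\tfrac12(\Psib-\Psi)+O(e^{-3w/4}),\label{relax}\\
\Lb p&=f\fb+O(e^{-3w/4}),\label{Lp}
\end{align}
and their conjugates. In particular $w$ increases along $L$ and $\Lb$. The backward integral curves of $L$ and $\Lb$ from a point of $\Dc_T$ therefore remain in $\Dc_T$ until they reach $\Hb$ and $H$, respectively.

\subsection{A comparison principle}

\begin{lem}\label{comp}
Let $F$ be a convex function of $\Psi$ that is invariant under orthogonal changes of frame and has Lipschitz constant at most $2K$. Let $\Pc\subset\Dc_T$ be compact, and let $F_*$ be the largest value taken on $\Pc$ by either of
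\[
F(\Psi)+e^{-w/2},\qquad F(\Psib)+e^{-w/2}.
\]
If the first function equals $F_*$ at $P\in\Pc$, then $\Pc$ contains no nontrivial backward $\Lb$-segment from $P$. The conjugate statement holds for the second function.
\end{lem}

\begin{proof}
At $P$ we have $F(\Psib)\leq F(\Psi)$. Move backward along $\Db$ for a short time $t$, using a parallel frame. By \eqref{relax}, $\Psi$ becomes $\Psi+\frac t2(\Psi-\Psib)+O(te^{-3w/4})+o(t)$. Convexity gives
\[
F\bigl(\Psi+\tfrac t2(\Psi-\Psib)\bigr)\geq F(\Psi)+\tfrac t2\bigl(F(\Psi)-F(\Psib)\bigr)\geq F(\Psi).
\]
By the conjugate of \eqref{Dw}, $e^{-w/2}$ increases by at least $\frac t4e^{-w/2}$. So the first function exceeds $F_*$ for all small $t>0$.
\end{proof}

\begin{lem}\label{zero}
We have $|\varpi|\lesssim\pb$, and the following estimates and their conjugates hold:
\begin{gather}
a\geq(2K\delta)^{-1},\qquad|\psi|\lesssim f\lesssim\delta p,\qquad\kappa\geq e^{-6\delta w},\qquad Lw\approx p\gtrsim1,\label{z1}\\
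|\omega|\lesssim p,\qquad|\sn_L\psi|\lesssim fp,\qquad|L\kappa|\lesssim\kappa p,\qquad|Lp|\lesssim p^2 .\label{z2}
\end{gather}
Moreover $f$, $\kappa$ and $p$ increase along $\Lb$, and their conjugates increase along $L$.
\end{lem}

\begin{proof}
On $H$, (A1) gives $a\geq(K\delta)^{-1}$, $|\chi|/\kappa\leq Ka$ and $p\geq K^{-1}$. Apply Lemma~\ref{comp} on $\Dc_T$ to $F=-a$ and to $F=|\chi/\kappa|-Ka$. This gives the bound on $a$ and $|\psi|\lesssim f$. Hence $f=p/a\lesssim\delta p$, and $Lw\approx\kappa a^2=p$ by \eqref{Dw}.

Since $f\geq\kappa\geq e^{-\sqrt\delta w}$, and likewise for $\fb$, the errors in \eqref{psi}, \eqref{kappa} and \eqref{Lp} are negligible. So $f$, $\kappa$ and $p$ increase along $\Lb$. Together with Lemma~\ref{jets}, this completes \eqref{z1}.

By \eqref{omega} and \eqref{Lp}, $|\Lb\omega|\lesssim f\fb\lesssim\Lb p$. As $\omega=1$ on $H$, we get $|\omega|\lesssim p$. In the same way \eqref{varpi} gives $|\varpi|\lesssim\pb$. Then \eqref{Ray} gives $|L\kappa|\lesssim\kappa p=f^2$.

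Let $X=\sn_L\psi$, and apply $\sn_L$ to \eqref{psi}. The commutator terms are $[L\varpi,\chi]$ and $(Lb^i)\pa_i\psi$. Using the bounds above and the conjugate of \eqref{psi}, we find
\[
\bigl|\sn_{\Lb}X-\tfrac12\kb X\bigr|\lesssim f^2\fb .
\]
On the other hand, \eqref{psi} and \eqref{Lp} give $\Lb(fp)-\frac12\kb fp\geq f^2\fb$. Since $|X|\leq K^2fp$ on $H$, comparison along $\Lb$ yields $|X|\lesssim fp$. The bound on $Lp$ follows from $p=f^2/\kappa$.
\end{proof}

We record three consequences. First, by Lemma~\ref{jets} and \eqref{z1},
\begin{equation}\label{wlow}
w-\tfrac12\log\ep^{-1}\gtrsim u+v .
\end{equation}
Second, integrating $Lb=\Ec$ from $\Hb$ and using \eqref{err},
\begin{equation}\label{bsmall}
|\pa^\alpha b|\leq(\ep e^{-u})^{1/3},\qquad|\alpha|\leq m .
\end{equation}
Third, let $0\leq\beta\leq1$ and suppose that $|Z|\leq e^{(\beta+C\delta)w}$ on $\Hb$. Gr\"onwall's inequality, with $w$ as the parameter, shows that
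\begin{equation}\label{transport}
|LZ|\leq C\delta p|Z|+e^{(\beta+C\delta)w}\quad\Longrightarrow\quad|Z|\leq e^{(\beta+C'\delta)w}.
\end{equation}

\subsection{Estimates for lower order terms}

\begin{prop}\label{low}
$\pa^\alpha Y$ is tame for $|\alpha|\leq m$, and $\pa^\alpha G$ is tame for $|\alpha|\leq m-1$.
\end{prop}

\begin{proof}
Lemma~\ref{comp} with $F=a$ on the sets $\Dc_{T'}$, $T'\leq T$, together with Lemma~\ref{jets}, shows that $a$ and $\ab$ are tame. Since $\Lb\log\kappa\leq2\kb\lesssim\delta\Lb w$, the function $\kappa$ is tame, and so is $\kb$. Hence $p$, $\pb$ and $Y$ are tame.

Let $1\leq j\leq m$, and assume that the derivatives of $Y$ of order less than $j$ are tame. Write $\pa^j$ for the collection of derivatives of order $j$, and put
\[
y=|\pa^j\psi|/f,\qquad\yb=|(\pa^j\psib,\pa^j\varpi)|/\fb .
\]
In components, $\sn_L=L$ and $\sn_{\Lb}\chi=\Lb\chi+[\varpi,\chi]$. Differentiate \eqref{psi}, its conjugate and \eqref{varpi} $j$ times. The term $[\varpi,\pa^\alpha\chi]$ is orthogonal to $\pa^\alpha\chi$, so it does not contribute to the derivative of the norm. The terms of order $j$ in $[\pa^\alpha,\Lb]\psi$ have coefficients at most $C\ep^{1/3}\leq\delta\pb$, by \eqref{bsmall}. Every other term of order $j$ is bounded by a multiple of $f\fb(y+\yb)$, and the remaining terms are tame. Since $\Lb f>0$, $L\fb>0$, and $1/f$, $1/\fb$ are tame, we obtain
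\[
\Lb y\leq C\delta\pb\,(y+\yb)+e^{C\delta w},\qquad L\yb\leq C\delta p\,(y+\yb)+e^{C\delta w}
\]
wherever $y$, respectively $\yb$, is nonzero.

Take $C_1$ much larger than $C$, and consider the largest value of $e^{-C_1\delta w}y$ and $e^{-C_1\delta w}\yb$ on $\Dc_T$. If it is attained on $H\cup\Hb$, it is at most $1$ by Lemma~\ref{jets}. Otherwise suppose that it is positive and attained by the first function. At that point $\yb\leq y$ and $C_1\delta(\Lb w)y\leq\Lb y$, so $\delta y\leq e^{C\delta w}$, and the value is again at most $1$. The other case is conjugate. This completes the induction.

To estimate $G$, differentiate the equations for $Le_A^i$ and $Le^A_i$, and
\begin{equation}\label{lapse}
L\varphi=f,\qquad L\log(\Omega^2/\kappa)=-|\psi|^2/\kappa,
\end{equation}
up to $m$ times. Then differentiate \eqref{eta} and the equation for $Lb$ up to $m-1$ times. In each case the coefficient of the highest derivative of the unknown is $O(f)=O(\delta p)$. So \eqref{transport} with $\beta=0$ applies inductively.
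\end{proof}

\subsection{Equations for the highest order terms}
Let Greek frame indices take the values $+,-,1,\dots,N$, and put $E_+=L$, $E_-=\Lb$ and $E_A=\Omega e_A$. The matrix $\mathring g_{\mu\nu}=\Omega^{-2}g(E_\mu,E_\nu)$ is constant. Define
\begin{gather*}
\nabla_{E_\mu}E_\nu=\Gamma^\lambda_{\mu\nu}E_\lambda,\qquad R(E_\mu,E_\nu)E_\sigma=R^\lambda{}_{\sigma\mu\nu}E_\lambda,\\
\Phi_\mu=E_\mu\varphi,\qquad\Theta_{\mu\nu}=\nabla^2\varphi(E_\mu,E_\nu),
\end{gather*}
and let
\[
U=(E^i_-,\ E_A^i,\ \Gamma,\ R,\ \Phi,\ \Theta),\qquad E^i_-=b^i .
\]
By Proposition~\ref{low}, $\pa^\alpha U$ is tame for $|\alpha|\leq m-3$.

We now write a closed system for $U$. First,
\begin{equation}\label{S1}
LE^i_\mu=(\Gamma^B_{+\mu}-\Gamma^B_{\mu+})E_B^i,\qquad L\Phi_\mu=\Theta_{+\mu}+\Gamma^\lambda_{+\mu}\Phi_\lambda .
\end{equation}
Next, consider the identity
\begin{equation}\label{S2}
E_\mu\Gamma^\lambda_{\nu\sigma}-E_\nu\Gamma^\lambda_{\mu\sigma}=R^\lambda{}_{\sigma\mu\nu}+\Gamma*\Gamma .
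\end{equation}
By \eqref{conn} and $E_A\log\Omega=\frac12\Omega(\eta+\etab)_A$, every component of $\Gamma$ is a constant linear combination of
\[
\Gamma^B_{A+}=\chi_{AB},\qquad\Gamma^B_{-+}=2\Omega\eta_B,\qquad\Gamma^-_{--}=-\omb,
\]
of their conjugates, and of the parts of $\Gamma^B_{\nu A}$ antisymmetric in $A,B$. The gauge gives $\Gamma^B_{++}=0$, $\Gamma^-_{+-}=0$ and $\Gamma^B_{+A}=\Gamma^A_{+B}$. Hence \eqref{S2} with $\mu=+$ is a transport equation along $L$ for the three displayed quantities and for the antisymmetric parts, because in each case the second derivative term vanishes. The three conjugates satisfy transport equations along $\Lb$ in the same way.

Finally, the Bianchi and Ricci identities and \eqref{ESF} give
\begin{equation}\label{S3}
\begin{aligned}
E_{[\iota}R^\lambda{}_{|\sigma|\mu\nu]}&=\Gamma*R,&
\mathring g^{\iota\mu}E_\iota R^\lambda{}_{\sigma\mu\nu}&=\mathring g^{-1}*(\Gamma*R+\Phi*\Theta),\\
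E_{[\iota}\Theta_{\mu]\sigma}&=\Gamma*\Theta+R*\Phi,&
\mathring g^{\iota\mu}E_\iota\Theta_{\mu\sigma}&=\mathring g^{-1}*(\Gamma*\Theta+R*\Phi).
\end{aligned}
\end{equation}
For fixed $\lambda$ and $\sigma$, the left sides have the form of the exterior derivative and the divergence of a two-form, respectively a one-form, on Minkowski space.

\subsection{Weights and symmetrization}
Put $\pi_+=p$, $\pi_-=\pb$, $\pi_A=(p\pb)^{1/2}$ and $\hat E_\mu=E_\mu/\pi_\mu$. The \emph{weight} of a component of $\Gamma$, $R$, $\Phi$ or $\Theta$ is the product of the $\pi$'s of its lower indices, divided by the $\pi$ of its upper index if it has one. The weight of $E^i_\mu$ is $\pi_\mu e^{-w/4}$.

\begin{lem}\label{weights}
Every component of $U$ other than $b$ is $\lesssim$ its weight in absolute value. Every weight $W$ satisfies $|\hat E_\mu\log W|\lesssim1$. The coordinate divergence of $\hat E_\mu$ is $\lesssim1$ in absolute value. Finally, $\hat E_\pm w\approx1$ and $|\hat E_Aw|\leq e^{-w/3}$.
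\end{lem}

\begin{proof}
Both $\pi_\mu$ and $1/\pi_\mu$ are tame, and $\Omega$ is $e^{-w/2}$ times a tame factor. So every term containing a factor $\Omega$, in particular every $E_A$-derivative, is much smaller than its weight. The other components of $\Gamma$ and $\Phi$ are built from $\omega,\chi,f$, which have weight $p$, and from $\omb,\chib,\fb,\varpi$, which have weight $\pb$. These are covered by Lemma~\ref{zero}.

We compute $R$ from \eqref{S2} with $\mu\neq\nu$, and $\Theta$ from $\Theta_{\mu\nu}=E_\mu\Phi_\nu-\Gamma^\lambda_{\mu\nu}\Phi_\lambda$. The only derivative terms without a factor $\Omega$ are those in
\[
|L\psi|\lesssim p^2,\qquad|\Lb\psib|\lesssim\pb^2,\qquad
|\Lb\psi|+|L\psib|+|\Lb\omega|+|L\omb|+|L\varpi|\lesssim p\pb .
\]
These bounds follow from Lemma~\ref{zero} and \eqref{psi}, \eqref{omega}, \eqref{varpi}, and their right sides are the required weights. The remaining claims follow from \eqref{Lp}, \eqref{z1}, \eqref{z2} and \eqref{bsmall}.
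\end{proof}

Let $U_j$ consist of the derivatives $\pa^\alpha U$ with $|\alpha|=j$, each divided by the weight of the corresponding component of $U$. Put $k=2m-6$.

\begin{lem}\label{system}
For $1\leq j\leq k$,
\begin{equation}\label{sym}
\Ac^\mu\hat E_\mu U_j=\mathcal B_jU_j+\mathcal F_j,\qquad
\|\mathcal B_j\|\lesssim1,\qquad|\mathcal F_j|\leq e^{C\delta w}\sum_{i<j}|U_i| .
\end{equation}
The matrices $\Ac^\mu$ are constant and symmetric, with $\|\Ac^\mu\|\lesssim1$, $\Ac^\pm\geq0$ and $\Ac^++\Ac^-=\mathrm{Id}$.
\end{lem}

\begin{proof}
Apply $\pa^\alpha$ to \eqref{S1}, to the transport equations obtained from \eqref{S2}, and to \eqref{S3}. Then divide by the weights. In each equation all terms have the same total weight, because $\pi_\mu\pi_\nu=p\pb$ whenever $\mathring g^{\mu\nu}\neq0$. The principal parts therefore keep their form, with $\hat E_\mu$ in place of $E_\mu$.

From \eqref{S3} retain the contraction of each exterior derivative with $\frac12(\hat E_++\hat E_-)$, and the components of each divergence orthogonal to that vector. These are the usual symmetric hyperbolic forms of Maxwell's equations and of the wave equation. Their characteristic speeds are at most one, which gives $\Ac^\pm\geq0$. The transport equations clearly have the stated form too.

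There are four kinds of terms of order $j$ outside the principal part.
\begin{enumerate}[(i)]
\item Terms with a derivative of a weight. These have coefficients $\lesssim1$ by Lemma~\ref{weights}.
\item Terms of the right sides in which all of $\pa^\alpha$ falls on one factor. These have coefficients $\lesssim1$ by the same lemma, since $b$ does not occur on the right sides.
\item Terms of $[\pa^\alpha,E_\mu]U$ with one derivative on $E^i_\mu$. These have coefficients at most $C(\ep^{1/3}+e^{-w/3})\leq1$.
\item The term $(\pa^\alpha E^i_\mu)\pa_iU$. By the choice of the weight of $E^i_\mu$, its coefficient is at most $e^{-w/4+C\delta w}\leq1$.
\end{enumerate}
Together they form $\mathcal B_jU_j$, with a bound independent of $m$.

Every other term is a product of two derivatives of $U$, each of order less than $j$, with total order at most $k+1$. One factor has order at most $m-3$ and is tame. In the equation for $E^i_\mu$, if that factor is a derivative of $E_B^i$, then it contains a factor $\Omega$, which compensates for the division by $e^{-w/4}$. This gives the bound on $\mathcal F_j$.
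\end{proof}

\subsection{Energy estimates and interpolation}

\begin{prop}\label{high}
There is $\Lambda\geq1$, depending only on $K$ and $n$, such that
\[
\|e^{-(\Lambda+2)w}\pa^\alpha U\|_{L^2(\Dc_T,\,du\,dv\,d\theta)}\leq1,\qquad|\alpha|\leq k .
\]
\end{prop}

\begin{proof}
Let $\Lambda_j=\Lambda+j/k$. By Lemmas~\ref{weights} and \ref{system}, the matrix $\Ac^\mu\hat E_\mu w$ is $\gtrsim\mathrm{Id}$. If $\Lambda$ is large in terms of $K$ and $n$, then \eqref{sym} gives, for the coordinate divergence,
\[
\Div\bigl(e^{-2\Lambda_jw}(U_j\cdot\Ac^\mu U_j)\hat E_\mu\bigr)\leq e^{-2\Lambda_jw}\bigl(|\mathcal F_j|^2-|U_j|^2\bigr).
\]
Integrate over $\Dc_T$. The outward flux through $\{w=T\}$ is nonnegative. By Lemma~\ref{jets}, the flux density on $H\cup\Hb$ is at most $e^{-w}\leq h^{-1/2}$, whose integral is at most $1$. For $\delta$ so small that $C\delta\leq1/k$, we obtain
\[
\|e^{-\Lambda_jw}U_j\|_{L^2}^2\leq1+C\sum_{i<j}\|e^{-\Lambda_iw}U_i\|_{L^2}^2 .
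\]
The norm with $i=0$ is bounded, by $|U_0|\lesssim e^{w/4}$ and \eqref{wlow}. By induction all these norms are at most $C$. The claim follows because the weights are tame.
\end{proof}

We now fix $m>n+3$ so large that
\begin{equation}\label{mfix}
\frac{6(\Lambda+2)}{m-n-3}\leq\frac1{20}.
\end{equation}

\begin{prop}\label{improve}
All inequalities in \eqref{boot} are strict on $\Dc_T$.
\end{prop}

\begin{proof}
In view of \eqref{z1}, \eqref{wlow} and Proposition~\ref{low}, only the last one remains.

Extend $U$ to $u<0$ by its Taylor polynomial of degree $k$ in $u$, and then to $v<0$ by its Taylor polynomial of degree $k$ in $v$. The coefficients are supplied by Lemma~\ref{jets}, and the extension is $C^k$. Given $P\in\Dc_T$, let $\ell=e^{-C_2\delta w(P)}$ and consider the cone
\[
\mathcal C=\{P-t\xi:\ 0\leq t\leq1,\ |\xi-\pa_v|\leq\ell\}.
\]
Since $Lw\gtrsim1$ and $\pa w$ is tame, we can choose $C_2$ so that $w$ decreases along each segment $t\mapsto P-t\xi$ for as long as it stays in $Q$. Thus $\mathcal C\cap Q\subset\Dc_{w(P)}$. If a segment leaves $Q$, then $h\leq e^{2w(P)}$ at the exit point. So the derivatives of the extension of order at most $k$ are bounded by $e^{C\delta w(P)}$ on $\mathcal C\setminus Q$. It follows that
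\[
\|U\|_{C^{m-3}(\mathcal C)}\leq e^{C\delta w(P)},\qquad\|U\|_{H^k(\mathcal C)}\leq Ce^{(\Lambda+2)w(P)} .
\]

The cone $\mathcal C$ contains an affine image of a fixed simplex with vertex $P$, where the linear part of the map and its inverse have norm at most $C/\ell$. On the fixed simplex we use Sobolev's inequality $\|Z\|_{C^{k-n}}\leq C\|Z\|_{H^k}$ and the interpolation inequality $\|Z\|_{C^6}\leq C\|Z\|_{C^0}^{1-6/l}\|Z\|_{C^l}^{6/l}$; see \cite{AF}. We apply the latter to $Z=\pa^\alpha U$, $|\alpha|\le m-3$, with $l=m-n-3$. By \eqref{mfix},
\[
|\pa^\alpha U(P)|\leq e^{(1/20+C\delta)w(P)},\qquad|\alpha|\leq m+3 .
\]
In particular this bound holds for $Y$.

Now repeat the last paragraph of the proof of Proposition~\ref{low} with three more derivatives. Each monomial in the source terms contains at most one factor that is not tame. So \eqref{transport} with $\beta=1/20$ gives $|\pa^\alpha G|\leq e^{(1/20+C\delta)w}$ for $|\alpha|\leq m+2$.
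\end{proof}

\section{Global existence and localization}

\subsection{Global existence on the torus}

\begin{prop}\label{global}
Every $T$ is good. Hence there is a smooth solution on a relatively open set $\Dc\subset Q$ containing $H\cup\Hb$, on which $w$ has compact sublevel sets and the estimates of Section~\ref{sec:est} hold.
\end{prop}

\begin{proof}
By (L1), every $T<\min_{S_0}w$ is good. By Proposition~\ref{improve} and compactness, the set of good $T$ is open. Suppose that its supremum $T_*$ is finite. By (L2) the solutions for $T<T_*$ agree, and by \eqref{wlow} the union of the sets $\Dc_T$ is bounded.

All derivatives of $U$ are bounded on this union. Indeed, suppose that those of order at most $m'\geq m-3$ are bounded. Repeat the energy estimate and the Sobolev inequality with $k=2m'$, now allowing all constants, including $\Lambda$, to depend on $m'$, $T_*$ and the data. This bounds the derivatives of order at most $2m'-n>m'$. The transport equations then bound all derivatives of $G$.

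So the solution is smooth and nondegenerate up to $\{w=T_*\}$. This hypersurface is spacelike, because
\begin{equation}\label{gradw}
g(\nabla w,\nabla w)=-e^w\,Dw\,\Db w+|\sn w|^2\leq-e^w .
\end{equation}
By (L3), and by (L1) near $S_0$, the solution extends to a neighborhood of it. The bounds \eqref{boot} hold on $\Dc_{T_*}$ by continuity and Lemma~\ref{jets}. Thus $T_*$ is good, which contradicts openness.

By Lemma~\ref{jets}, $w$ is bounded on compact parts of $H\cup\Hb$. Hence $H\cup\Hb\subset\Dc$.
\end{proof}

\subsection{Localization}\label{sec:loc}
Let $X=X^+L+X^-\Lb+Z$ be a future causal vector, with $Z$ tangent to the sections. Then $X^\pm\geq0$ and $|Z|_\gamma\leq\Omega(X^++X^-)$. Hence
\begin{equation}\label{causal}
|Z^i|\leq e^{-w/3}(X^++X^-),\qquad Xw\gtrsim X^++X^- .
\end{equation}
With \eqref{wlow} and \eqref{bsmall}, this shows that the total variation of $\theta$ along any causal curve in $\Dc$ is at most $\ep^{1/7}$.

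Now let $S$ be any closed manifold. Cover it by finitely many coordinate balls $B_{1/2}$ whose concentric balls $B_2$ lie in charts. For each of them choose a smooth map $\mathbb T^N\to B_2$ that is the identity on a copy of $B_1\subset\mathbb T^N$. Compose the component functions of the data with this map. The constraints and (A1) contain no $\theta$-derivatives, so they are preserved, and (A2) holds with $2\delta$ in place of $\delta$. After halving $\delta$ once, we may therefore apply Proposition~\ref{global}.

The causal past of a point lying over $B_{1/2}$ projects into $B_1$. By (L2) and the compactness of the sublevel sets of $w$, neither the domain nor the solution over $B_{1/2}$ depends on the extension. The local solutions thus patch together. Proposition~\ref{global} and the pointwise estimates above hold for $S$, the frame dependent ones being understood chart by chart.

\section{The transition from null to spacelike singularities}

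\subsection{Physical quantities in terms of the rescaled variables}
Let $\gamma_0=\gamma|_{S_0}$ and $\rho=(\det\gamma/\det\gamma_0)^{1/2}$. Then
\begin{equation}\label{rho}
L\rho=-\kappa\rho,\qquad\Lb\rho=-(\kb+\Div_{\gamma_0}b)\rho .
\end{equation}
The final area elements of the initial hypersurfaces are
\[
\rho_+(\theta)=\lim_{v\to\infty}\rho(0,v,\theta),\qquad\rho_-(\theta)=\lim_{u\to\infty}\rho(u,0,\theta).
\]
By \eqref{ESF} and \eqref{z1}, the scalar curvature satisfies
\begin{equation}\label{scal}
R_g=-a\ab\,e^w+|\sn\varphi|^2\leq-e^w .
\end{equation}

The future unit vector parallel to the mean curvature vector of the sections is $\nv=\frac12e^{w/2}(D+\Db)$. The expansion normalized Weingarten map is
\[
\mathcal K=(\Div\nv)^{-1}\,\nabla\nv|_{\nv^\perp}.
\]
Put $e_0=\frac12e^{w/2}(D-\Db)$. By \eqref{conn}, $g(\nabla_{e_0}\nv,e_0)$ is the sum of $(L-\omega)\bigl(e^{w/2}/(2\kappa)\bigr)$ and its conjugate. Using \eqref{Ray} and \eqref{Dw}, we find
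\begin{equation}\label{wein}
\begin{aligned}
g(\nabla_{e_0}\nv,e_0)&=\tfrac14e^{w/2}\bigl(2-|\Psi|^2-|\Psib|^2\bigr)+O(e^{-w/4}),\\
g(\nabla_{e_A}\nv,e_B)&=\tfrac12e^{w/2}\bigl(\chi/\kappa+\chib/\kb\bigr)_{AB},\\
\nv\varphi&=\tfrac12e^{w/2}(a+\ab).
\end{aligned}
\end{equation}
The mixed components $g(\nabla_{e_0}\nv,e_A)$ and $g(\nabla_{e_A}\nv,e_0)$ are tame.

\subsection{The main theorem}
We write $\vv=1+v$.

\begin{thm}\label{main}
Let $n\geq4$, $K\geq1$, and let $S$ be a closed manifold of dimension $n-2$. There are $M\in\mathbb N$, $\delta>0$ and $\ep_0>0$ with the following property. For admissible data with $\ep\leq\ep_0$, the maximal future development has the form \eqref{metric} on a relatively open set $\Dc\subset Q$, and the following hold.
\begin{enumerate}[(a)]
\item Along every future inextendible causal curve $R_g\to-\infty$, and the curve has finite length. In particular the development is future $C^2$-inextendible.

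\item The fields $\rho$ and $b$ have $C^2$ extensions to $Q$ for which $\Dc=\{\rho>0\}$. The set $\Sc=\{\rho=0\}$ is empty or a $C^2$ hypersurface transversal to $L$ and $\Lb$. If $(0,v,\theta')$ is the initial point of the $\Lb$-curve through $(u,v,\theta)$, then
\begin{equation}\label{area}
\rho(u,v,\theta)=\rho(u,0,\theta)+\rho(0,v,\theta')-1+O(\ep^{1/5}).
\end{equation}
In particular, $\Sc$ is empty if $\inf\rho_++\inf\rho_->1+\ep^{1/6}$.

\item The singularity $\Sc$ is spacelike. That is, every future inextendible causal curve on which $u+v$ is bounded converges to a point $P\in\Sc$, and the closure of its past is compact in $Q$ and meets $\Sc$ only at $P$.

\item As any $P\in\Sc$ is approached along $L$ or $\Lb$, the eigenvalues of $\mathcal K$ and the ratio $\nv\varphi/|\Div\nv|$ converge to numbers $q_0,\dots,q_N$ and $q_\varphi>0$ that satisfy \eqref{Kasner}. Here $q_0$ belongs to the direction $e_0$. All the exponents are positive if
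\begin{equation}\label{convex}
\chi\leq-K^{-1}\kappa\gamma\ \text{ on }H,\qquad\chib\leq-K^{-1}\kb\gamma\ \text{ on }\Hb .
\end{equation}
\end{enumerate}
Now fix $s>1$, let $\ep_0$ also depend on $s$, and assume that $f\approx\vv^{-s}$ on $H$. Here and in (e) and (f), the implicit constants may depend on the data.
\begin{enumerate}[(a)]
\setcounter{enumi}{4}
\item The function $\rho$ extends continuously to $v=\infty$, and $\CH=\{v=\infty,\ \rho>0\}$ is nonempty. In the coordinates $(u,V,\theta)$, with $V=-e^{-v}$, the fields $g$ and $\varphi$ extend continuously across $\CH$, and $\CH$ is a null hypersurface. Near each of its points, $\pa_V\varphi\approx|V|^{-1}\bigl|\log|V|\bigr|^{-s}$, which is in $L^r$ for no $r>1$.

\item Assume also that
\begin{equation}\label{collapse}
\sup\rho_++\sup\rho_-<1-\ep^{1/6}.
\end{equation}
Then every generator of $\CH$ ends at a point of $\Jc=\{v=\infty,\ \rho=0\}$. The set $\Jc$ is homeomorphic to $S$ and is the intersection of the closures of $\CH$ and $\Sc$. On $\Sc$ near $\Jc$,
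\[
1-q_0\approx v^{-1},\qquad q_\varphi\approx v^{-1/2},\qquad|q_A|\lesssim v^{-1/2}\quad(1\leq A\leq N).
\]
If \eqref{convex} holds, then $q_A\approx v^{-1}$.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem~\ref{main}}\leavevmode

\step{Curvature blowup.}
By \eqref{gradw}, $w$ is a time function on $\Dc$, and its sublevel sets are compact. So past directed causal curves can be continued until they reach $H\cup\Hb$, and $w\to\infty$ along future inextendible ones. By \eqref{gradw}, the length of a causal curve is at most $\int e^{-w/2}dw$. By \eqref{scal}, $R_g\to-\infty$ as $w\to\infty$. Thus no future directed timelike curve can leave $\Dc$ in a $C^2$ extension, and $\Dc$ is maximal. This proves (a).

\step{The area element.}
At the boundary of $\Dc$ in $Q$ we have $w\to\infty$. There $\Ec$, $\Ec/\kappa$ and $\Ec/\kb$ tend to zero together with three derivatives. Their extensions by zero are therefore $C^3$ on $Q$. We extend $b$ by solving $Lb=\Ec$, which preserves \eqref{bsmall} for $|\alpha|\le3$. By \eqref{bsmall}, Lemma~\ref{jets} and the monotonicity of $\kb$,
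\begin{equation}\label{divb}
|\Div_{\gamma_0}b|\leq(\ep e^{-u})^{1/4}\ \text{ on }Q,\qquad|\Div_{\gamma_0}b|\leq\ep^{1/5}\kb\ \text{ on }\Dc .
\end{equation}
Put $\zeta=\kappa\rho$ and $\zb=\kb\rho$. By \eqref{kappa} and \eqref{rho},
\[
\Lb\log\zeta=-\Div_{\gamma_0}b+\Ec/\kappa,\qquad L\log\zb=\Ec/\kb .
\]
These equations extend $\zeta$ and $\zb$ to positive $C^2$ functions on $Q$, and give
\begin{equation}\label{zeta}
\zeta=(1+O(\ep^{1/4}))\,\zeta(0,v,\theta'),\qquad\zb=(1+O(\ep^{1/4}))\,\zb(u,0,\theta).
\end{equation}
We extend $\rho$ by solving $L\rho=-\zeta$.

Suppose that an $L$-curve from $\Hb$ first leaves $\Dc$ at $P\in Q$. Lemma~\ref{comp}, applied to the sets $\Dc_T\cap\{u\leq u(P),\,v\leq v(P)\}$, shows that $\Psi$ and $\Psib$ are bounded on $\Dc\cap\{u\leq u(P),\,v\leq v(P)\}$. Hence $Dw$ is bounded along the curve. Since $D\log\rho=-1$ and $w\to\infty$, we get $\rho(P)=0$. The curve does not return to $\Dc$, and $L\rho<0$ on $Q$. Therefore $\Dc=\{\rho>0\}$. On $\Sc$ we have $L\rho=-\zeta<0$ and, by continuity, $\Lb\rho=-\zb<0$.

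To prove \eqref{area}, fix $(u,\theta)$ and regard $\theta'$ as a function of $v$. Along an $\Lb$-curve, $\int|\pa_\theta b|\,du\lesssim1$ and $\int|\pa_vb|\,du\lesssim(\ep e^{-v})^{2/5}$. Hence $|\theta'(v)-\theta'(\tilde v)|\lesssim(\ep e^{-\tilde v})^{2/5}$ for $\tilde v\leq v$. By Lemma~\ref{jets}, $|\pa_\theta\log\zeta|\leq h^{C\delta}$ on $H$. So \eqref{zeta} gives
\[
\zeta(u,\tilde v,\theta)=(1+O(\ep^{1/4}))\,\zeta(0,\tilde v,\theta'(v)),\qquad0\leq\tilde v\leq v .
\]
Integration in $\tilde v$ yields \eqref{area}. This proves (b).

\step{The spacelike character of $\Sc$.}
By \eqref{causal}, a causal curve is Lipschitz as a function of $u+v$. If it is future inextendible and $u+v$ is bounded, it therefore converges to a point $P\in\Sc$. Its past lies in the compact set $\{u\leq u(P),\,v\leq v(P)\}$. On this set $\zeta$ and $\zb$ are bounded below and $\pa_\theta\rho$ is bounded. So \eqref{causal} gives $X\rho\leq-c(X^++X^-)$ wherever $w$ is large, with $c>0$ depending on $P$. Consequently, a point $P'$ in the past of the curve with $w(P')$ large lies within coordinate distance $O(\rho(P'))$ of $P$. This proves (c).

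\step{Asymptotic pointwise Kasner behavior.}
Fix $P=(u_P,v_P,\theta_P)\in\Sc$. In this step constants may depend on $P$. Let $u\mapsto(u,v_P,\vartheta(u))$ be the $\Lb$-curve through $P$. Consider, near $P$, the surface
\[
\Pi=\{(u,v,\vartheta(u)):\ u\leq u_P,\ v\leq v_P\}\setminus\{P\}\subset\Dc .
\]
On it we use $x=\zeta(P)(v_P-v)$, $y=\zb(P)(u_P-u)$ and $r=x+y$. Then $\rho=r+O(r^2)$. Since $Dw\geq4$ and $D\log\rho=-1$, we have $e^{-w}=O(r^4)$. The coordinate vector field of $\Pi$ in the $u$-direction is $\Lb+O(e^{-4w/5})\pa_\theta$, because $Lb=\Ec$. Thus, on functions with tame first derivatives,
\[
-r\pa_x=(1+O(r))D,\qquad-r\pa_y=(1+O(r))\Db+O(r^2).
\]

We know that $\Psi$ and $\Psib$ are bounded on $\Pi$. By \eqref{z2}, $|\sn_D\Psi|\lesssim a^3$. With \eqref{relax} and the conjugate statements, this bounds all $D$- and $\Db$-derivatives of $\Psi$ and $\Psib$. Introduce $\tau=-\log r$ and $\xi=x/r\in[0,1]$, so that
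\[
-r\pa_y=\pa_\tau+\xi\pa_\xi,\qquad-r\pa_x=\pa_\tau-(1-\xi)\pa_\xi .
\]
Then $|\Psi-\Psib|^2$ is uniformly Lipschitz in $(\tau,\xi)$.

Let $F$ be one of the polynomials $|\Psi|^2$, $a$ and $\tr\bigl((\chi/\kappa)^j\bigr)$, $j\leq N$. Put $F_+=F(\Psi)$ and $F_-=F(\Psib)$. By \eqref{relax} and Taylor's formula,
\begin{equation}\label{Fpm}
\begin{aligned}
(\pa_\tau+\xi\pa_\xi)F_+&=\tfrac12(F_--F_+)+\mathcal R_+,\\
(\pa_\tau-(1-\xi)\pa_\xi)F_-&=\tfrac12(F_+-F_-)+\mathcal R_-,
\end{aligned}
\end{equation}
where $\mathcal R_\pm=O(|\Psi-\Psib|^2+r)$. For $F=|\Psi|^2$ we have more precisely $\mathcal R_\pm=-\frac12|\Psi-\Psib|^2+O(r)$. Define
\[
\mu_\pm=\Bigl(\frac{1-\xi}\xi\Bigr)^{\pm1/2},\qquad I_F(\tau)=\int_0^1(\mu_+F_++\mu_-F_-)\,d\xi .
\]
When we differentiate $I_F$ using \eqref{Fpm}, the terms without $\mathcal R_\pm$ add up to $\pa_\xi\bigl(\sqrt{\xi(1-\xi)}\,(F_--F_+)\bigr)$, whose integral vanishes. Hence
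\begin{equation}\label{mono}
I_F'(\tau)=\int_0^1(\mu_+\mathcal R_++\mu_-\mathcal R_-)\,d\xi .
\end{equation}
The functions $I_F$ are bounded. Taking $F=|\Psi|^2$, we conclude that
\[
\int^\infty\!\!\int_0^1(\mu_++\mu_-)|\Psi-\Psib|^2\,d\xi\,d\tau<\infty .
\]
By the Lipschitz bound, $\Psi-\Psib\to0$ uniformly in $\xi$ as $\tau\to\infty$. By \eqref{mono}, each $I_F$ has a limit.

Now \eqref{Fpm} shows that $r\pa_yF_+$, $r\pa_xF_-$ and $F_+-F_-$ all tend to zero. Two points with the same value of $r$ can be joined by an $x$-segment and a $y$-segment on which $r\leq x+y\leq2r$. So the oscillation of $F_\pm$ in $\xi$ tends to zero, and $F_\pm\to\pi^{-1}\lim I_F$.

Thus $a$ and $\ab$ have a common limit $a_*\geq(2K\delta)^{-1}$. The eigenvalues of $\chi/\kappa$ and $\chib/\kb$ have common limits $\lambda_A$, with $\sum\lambda_A=-1$. Put $\Xi=a_*^2+\sum\lambda_A^2$. By \eqref{wein}, the limits in (d) exist and equal
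\begin{equation}\label{exps}
q_0=\frac{\Xi-1}{\Xi+1},\qquad q_A=\frac{-2\lambda_A}{\Xi+1},\qquad q_\varphi=\frac{2a_*}{\Xi+1}.
\end{equation}
These satisfy \eqref{Kasner}. If \eqref{convex} holds, apply Lemma~\ref{comp} to the largest eigenvalue of $\chi/\kappa$. This gives
\begin{equation}\label{lam}
-1\leq\lambda_A\leq-(2K)^{-1},
\end{equation}
and (d) is proved.

\step{Estimates for polynomial tails.}
Fix $u_1<\infty$ and work in $\Dc\cap\{u\leq u_1\}$. For the rest of the proof, constants may depend on $u_1$ and on the data, except for those in $O(\ep^{1/5})$. Put
\[
z=\vv^{1-2s},\qquad\beta=\frac s{2s-1}\in\Bigl(\frac12,1\Bigr),\qquad\af=\frac a{\sqrt\rho},\qquad\afb=\frac{\ab}{\sqrt\rho}.
\]
Then $z^{-\beta}=\vv^s$ and $z^{1/2-\beta}=\vv^{1/2}$. On $H$ we have $\kappa\approx\vv^{-2s}$, $\rho\approx1$ and $\af\approx z^{-\beta}$. By \eqref{zeta},
\begin{equation}\label{Lrho}
-L\rho=\zeta\approx\vv^{-2s}\approx-Lz\quad\text{on }Q .
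\end{equation}

Integrate the scalar component of \eqref{relax} and of its conjugate. Using \eqref{rho}, \eqref{divb} and $a,\ab\geq1$, we obtain
\begin{equation}\label{Volterra}
\begin{aligned}
\af&=(1+O(\ep^{1/5}))\Bigl(\af|_H+\frac12\int\afb\,\frac{d\rho'}{\rho'}\Bigr),\\
\afb&=(1+O(\ep^{1/5}))\Bigl(\afb|_{\Hb}+\frac12\int\af\,\frac{d\rho'}{\rho'}\Bigr).
\end{aligned}
\end{equation}
The integrals are over the backward $\Lb$-curve and the backward $L$-curve, respectively, parametrized by the area element $\rho'\geq\rho$.

Let $B_T$ be the maximum of $\rho^\beta\afb$ on $\Dc_T\cap\{u\leq u_1\}$. The first formula gives
\[
\af\leq Cz^{-\beta}+\frac{1+O(\ep^{1/5})}{2\beta}B_T\,\rho^{-\beta}.
\]
Insert this into the second formula. On the backward $L$-curve we have $z\gtrsim\rho'-\rho$, by \eqref{Lrho}. Moreover $\int_\rho^\infty(\rho'-\rho)^{-\beta}d\rho'/\rho'=C\rho^{-\beta}$, because $0<\beta<1$. Therefore
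\[
B_T\leq C+\frac{1+O(\ep^{1/5})}{4\beta^2}B_T .
\]
Since $4\beta^2>1$, the numbers $B_T$ are bounded once $\ep$ is small in terms of $s$. We conclude that
\begin{equation}\label{ab}
\afb\lesssim\rho^{-\beta},\qquad z^{-\beta}\lesssim\af\lesssim z^{-\beta}+\rho^{-\beta}.
\end{equation}

\step{The Cauchy horizon.}
By \eqref{Lrho}, $\rho$ converges uniformly as $v\to\infty$, and its limit is positive at $u=0$. Fix $\rho_0>0$. The set $\{\rho\geq\rho_0\}$ is invariant under the backward flows of $L$ and $\Lb$. On it, \eqref{ab} gives
\[
f=\zeta\af/\sqrt\rho\approx\vv^{-s},\qquad\fb\lesssim1 .
\]
Since $|\Lb\omega|\lesssim f\fb$ and $\omega=1$ on $H$, also $|\omega-1|\lesssim\vv^{-s}$. By \eqref{frame}, the $v$-derivatives of $e_A^i$, $e^A_i$, $b$, $\varphi$ and $\log(\Omega^2e^v)$ are all $O(\vv^{-s})$. These functions therefore converge uniformly near each point of $\CH$. As $\Omega^2du\,dv=\Omega^2e^vdu\,dV$, the metric is continuous and nondegenerate up to $V=0$, and $\{V=0\}$ is null. We may continue $g$ and $\varphi$ to $V>0$ so that they are independent of $V$ there. Finally $\pa_V\varphi=e^vf$. This proves (e).

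\step{The junction.}
By \eqref{err} and \eqref{wlow}, $b$ converges in $C^1$ as $v\to\infty$. So $\Lb$ has a flow on $\{v=\infty\}$, which is the limit of its flows on the level sets of $v$. The generators of $\CH$ are parts of its orbits.

Suppose that $\rho\geq0$ at $(u,\infty,\theta)$. Then $(u,v,\theta)\in\Dc$ for all $v$. On the backward $\Lb$-curves from these points, $\Lb\rho\leq-\frac12\zb$, and by \eqref{zeta} $\zb$ is bounded below uniformly in $v$. Letting $v\to\infty$, we see that $\rho>0$ at all earlier points of the orbit through $(u,\infty,\theta)$.

The functions $\rho(u,0,\cdot)$ decrease to $\rho_-$ and $S$ is compact. So \eqref{collapse} and \eqref{area} give a $u_1$ with $\rho(u_1,\infty,\cdot)<0$. Hence $\rho$ vanishes exactly once on each orbit. It does so at some $u<u_1$, and changes sign there. The zero therefore depends continuously on the orbit, and $\Jc$ is homeomorphic to $S$ and lies in the closure of $\CH$.

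If $\rho(u,\infty,\theta)<0$, then the $L$-curve labelled by $(u,\theta)$ meets $\Sc$ at a point where $z\approx|\rho(u,\infty,\theta)|$, by \eqref{Lrho}. So $\Jc$ also lies in the closure of $\Sc$. By the continuity of $\rho$, the two closures have no other common point.

It remains to find the rates. Let $P_0\in\Dc$ have $u\leq u_1$, $v=v_0$ and $\rho(P_0)\leq z_0:=z(v_0)$. Take $v_0$ so large that $\rho>2z_0$ on $(H\cup\Hb)\cap\{u\leq u_1\}$. Let $\Pc$ be the closure of the set of points reached from $P_0$ by finitely many backward $L$- and $\Lb$-segments. It is a compact subset of $\Dc$, invariant under both backward flows. Along backward $\Lb$-segments $\rho$ increases and $z$ is constant. With \eqref{Lrho}, this gives $0\leq z-z_0\lesssim\rho$ on $\Pc$.

On $\Pc\cap\{z_0\leq\rho\leq2z_0\}$ we thus have $z\approx z_0$, and \eqref{ab} gives $a\approx v_0^{1/2}$ and $\ab\lesssim v_0^{1/2}$. Integrating across this band in the second formula of \eqref{Volterra}, we get $\ab\gtrsim v_0^{1/2}$ on $\Pc\cap\{\rho=z_0\}$. Now apply Lemma~\ref{comp} on $\Pc\cap\{\rho\leq z_0\}$ to $F=a$ and to $F=-a$. The extreme values are attained where $\rho=z_0$, so $a(P_0)\approx v_0^{1/2}$.

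Letting $P_0$ tend to $\Sc$ gives $a_*\approx v^{1/2}$. Since $|\lambda_A|\lesssim a_*$, we have $\Xi\approx v$. The rates in (f) follow from \eqref{exps} and \eqref{lam}. \qed

\subsection{An open set of data}
Write $\gamma=\rho^{2/N}\hat\gamma$, so that $\det\hat\gamma=\det\gamma_0$. The free data are $(\hat\gamma,\varphi)$ on $H\cup\Hb$ and $(\kappa,\kb,\eta,\Omega_0)$ on $S_0$. The trace free part of $\chi$, as an endomorphism, is $\hat\chi=\frac12\hat\gamma^{-1}\pa_v\hat\gamma$, and $\sn_L\hat\chi=\pa_v\hat\chi$. The norms of both are determined by $\hat\gamma$.

For $s>1$ we measure smooth free data by the $C^M$ norms of $(\gamma_0,\varphi,\kappa,\kb,\eta,\log\Omega_0)$ on $S_0$, together with
\begin{equation}\label{norm}
\sup_H\ \max_{|\alpha|\leq M}\ \vv^s\,|\pa^\alpha\pa_v(\hat\gamma,\varphi)|
\end{equation}
and its conjugate. Only tangential derivatives are taken.

\begin{prop}\label{open}
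Let $K\geq3$ and $s>1$, and let $M$ and $\delta$ be as in Theorem~\ref{main}. Consider free data of finite norm such that, on $H$,
\begin{gather*}
\inf\vv^sf>0,\qquad\sup f<\delta,\qquad\sup\frac{|Lf|}f<\frac18,\\
\sup\frac{|\hat\chi|+|\sn_L\hat\chi|}f<1,\qquad\inf_\theta\int_0^\infty f^2dv>2,
\end{gather*}
with $\frac12f^2<\kappa<3f^2$ on $S_0$, and such that the conjugate conditions hold. If $\Omega_0=\ep$ is small enough, then all free data in a neighborhood of these generate admissible data with $f\approx\vv^{-s}$ on $H$ that satisfy \eqref{collapse}. Hence (a)--(f) hold on this neighborhood.
\end{prop}

\begin{proof}
The constraint \eqref{Ray} on $H$ is equivalent to the following ODE for $\varkappa=\kappa/f^2$:
\[
L\varkappa=1+\frac{|\hat\chi|^2}{f^2}+\frac{f^2\varkappa^2}N-\Bigl(1+\frac{2Lf}f\Bigr)\varkappa .
\]
The right side is positive at $\varkappa=\frac12$ and, as $\delta$ is small, negative at $\varkappa=3$. So the solution is global and $\frac12<\varkappa<3$. It follows that $|L\kappa|\leq3f^2$, and (A1) holds.

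Differentiating $L\kappa+\kappa=\kappa^2/N+|\hat\chi|^2+f^2$ shows inductively that the derivatives of $\kappa$ of order at most $M$ are $O(\vv^{-2s})$. Hence those of $\log\rho$, $\gamma$ and $\varphi$ are bounded, as is $\gamma^{-1}$, while $1/f$ grows polynomially. These bounds do not depend on $\ep$, so (A2) holds for small $\ep$. Also $\rho_+=\exp(-\int_0^\infty\kappa\,dv)<e^{-1}$. The same argument applies on $\Hb$, and \eqref{collapse} follows.

The hypotheses are open conditions in the chosen norm, and all the bounds above are locally uniform.
\end{proof}

These conditions can be met with any metric $\gamma_0$ and any one-form $\eta$ on $S$. For example, take $\hat\gamma=\gamma_0$, $f=\frac\delta2(1+cv)^{-s}$ and $\fb=\frac\delta2(1+cu)^{-s}$ with $c>0$ small, and $\kappa=\kb=\delta^2/4$ on $S_0$. This example also satisfies \eqref{convex} when $K\geq N$.

\end{document}
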